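\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{notation}{Notation}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbf{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\bY}{\mathbf{Y}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\tH}{\widetilde{H}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\gr}{gr}

\begin{document}

\title{Elementary computation of a cohomologically semistable model\\ of the Lubin-Tate tower of prime height}
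\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In odd residue characteristic, Weinstein determined the components of a semistable model of the Lubin-Tate curve of any level, up to purely inseparable maps. In higher dimension and beyond level one, the known results on the reduction concern individual affinoids. We describe the whole tower when its height is a prime $n$ different from the residue characteristic $p$, for every local field and every level. We construct an explicit model all of whose formal fibres have the prime-to-$p$ cohomology of tori, as those of a semistable model do. We give equations, up to purely inseparable maps, for all its irreducible components. The proof is local and does not use the local Langlands correspondence.
\end{abstract}

\section{Introduction}

Let $F$ be a non-archimedean local field with residue field $\FF_q$ of characteristic $p$, and fix a uniformizer $\pi$. We work over the completion $\C$ of an algebraic closure of $F$. A model of a rigid space over $\C$ is a flat formal $\OO_\C$-scheme, locally of finite type, with this generic fibre. The points which specialize to a closed point $x$ form the formal fibre $]x[$. In a semistable model, the formal fibre at a point where $r+1$ components meet has the prime-to-$p$ cohomology of an $r$-dimensional torus. This is the property which makes its nearby cycles computable. We call a model {\it cohomologically semistable} if its special fibre is reduced and all its formal fibres have the prime-to-$p$ cohomology of tori. For curves this is equivalent to semistability.

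For a compact open subgroup $K\subset\GL_n(F)$, let $\MM_K$ be the Lubin-Tate space of height $n$ and level $K$ over $\C$. It has dimension $n-1$. The deformation space $\mathcal{X}(\pi^m)$ with Drinfeld level structure is open and closed in $\MM_K$ for $K=1+\pi^mM_n(\OO_F)$. Let $D$ be the division algebra over $F$ of invariant $1/n$.

The case $n=2$ has a long history. Building on the work of Coleman-McMurdy \cite{CM}, Tsushima \cite{Ts} computed the stable reduction of $\mathcal{X}(\pi^2)$ in equal characteristic, and Imai-Tsushima \cite{IT1} treated level three. Weinstein \cite{W2} treated all levels for $p\ne2$. Such a computation has two parts. One finds affinoids with interesting reduction, and one shows that their complement consists of discs and annuli. For the second part, Weinstein uses the Deligne-Carayol theorem to see that his affinoids exhaust the cohomology.

For $n\ge3$, Yoshida \cite{Y} treated level one. The problem of constructing, at every level, a model on which the nearby cycles can be computed is posed in the introduction of \cite{BW}. Much is known about the first part. Affinoids around CM points were found by Weinstein \cite{W1}, Boyarchenko-Weinstein \cite{BW}, Imai-Tsushima \cite{IT2} and Tokimoto \cite{To}, and more recently by Takaya \cite{Ta} and Onishi \cite{O}. As far as we know, the second part has not been carried out at arbitrary level for any $n\ge3$. Counting global cohomology does not control the formal fibres in higher dimension.

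In this paper we carry out both parts for all prime heights $n\neq p$.

\begin{theorem}\label{main}
Let $n$ be a prime different from $p$. For every $K$, the space $\MM_K$ has an explicit model $\mathfrak{M}_K$ with reduced and stratified special fibre, which has the following properties.
\begin{enumerate}
\item[(a)] If $x$ is a closed point of a stratum of codimension $r$, then
$$H^i(\,]x[\,,\FF_\ell)\simeq\textstyle\bigwedge^i\FF_\ell^{\,r}$$
for all $i$ and all primes $\ell\ne p$. If $r=0$, then $]x[$ maps to an open polydisc of dimension $n-2$ with open discs as geometric fibres.
\item[(b)] The perfection of each open stratum is an open subscheme of $\mathcal{N}^{\rm perf}/J$. Here $J$ is a finite group acting freely, and $\mathcal{N}$ is a connected component of one of the five varieties below. Each of the five occurs, with $J=1$, if $K$ is small enough.
\item[(c)] The complements of the CM points in the spaces $\MM_K$ have models $\mathfrak{M}^\circ_K$ which satisfy (a) and (b), and which form a tower with finite transition maps and with an action of $\GL_n(F)\times D^\times$.
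\end{enumerate}
\end{theorem}

The varieties are the following. We write $\mu(x_1,\dots,x_m)=\det(x_j^{q^{i-1}})$ for the Moore determinant. In 4 and 5, the indices and the parameter $f$ lie in $\ZZ/n$.
\begin{enumerate}
\item $\mu(x^{(1)})\cdots\mu(x^{(m)})=1$, where $x^{(i)}\in\mathbb{A}^{n_i}$ and $n_1+\dots+n_m=n$.
\item $y^{q^n}-y=\sum_{i=1}^{n-1}e_i\bigl(x_{n-i}-x_{n-i}^{q^n}\bigr)$, where $e_k=-x_k^{q^k}-\sum_{i=1}^{k-1}e_ix_{k-i}^{q^k}$.
\item $y^{q^n}-y=\sum_{i=1}^{n-1}\bigl(x_i^{q^n}-x_i\bigr)x_{n-i}^{q^i}$.
\item $y^q-y=\sum_ie_i(e_{i+f+1}-e_{i+f})$, \ $\sum_ie_i=0$.
\item $y^q-y=\sum_ie_i(x_{i+f}-x_{i+f-1}^q)$, \ $x_i^q-x_i=e_i-e_{i+1}$, \ $\sum_ie_i=\sum_ix_i=0$.
\end{enumerate}
The first one with $m=1$ is the Deligne-Lusztig variety of \cite{Y}. Varieties of types 2 and 3 go back to \cite{W1} and \cite{BW}, and those of types 4 and 5 to \cite{IT2} and \cite{To}. We derive the equations again, since we also need the spaces between these affinoids. What is new is that the list is complete, and that no further vanishing cycles lie in any formal fibre. For $n=2$ we obtain a local proof of Weinstein's theorem. For $n\ge3$ we do not claim that $\mathfrak{M}_K$ is semistable or log smooth in the strict sense.

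The model has the following shape. We construct one model $\mathfrak{P}$ of the Gross-Hopkins period space $\PP^{n-1}$ minus the CM points, and normalize it in $\MM_K$. Its dual complex is a barycentrically subdivided simplex to which finitely many trees are attached. The simplex parametrizes Newton polygons, as in the work of Fargues \cite{F}, and carries the varieties of type 1. The ends of the trees are the CM points. The trees growing from the vertices of the simplex carry types 2 and 3. Those growing from its barycenter carry types 4 and 5.

In Section 3 we define the relevant subspaces of $\PP^{n-1}$. Section 4 contains the main tool. It shows that the entire tower is acyclic over a polydisc, provided that a certain hyperplane is not approximately preserved by any non-scalar matrix over $F$. This is a quantitative form of the absence of extra endomorphisms, a condition which also governs the smoothness theorem of Ivanov-Weinstein \cite{IW}. The way in which translations are used in the proof is in the spirit of \cite{AS}. In Section 5 we compute the reductions, and check the condition on every residue class without CM points. Theorem \ref{main} is proved in Section 6.

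\begin{notation}
The valuation $v$ is normalized by $v(\pi)=1$, and we fix compatible rational powers of $\pi$. We write $f\equiv g\pmod{r+}$ if $v(f-g)>r$. Elements of finite fields are identified with their Teichm\"uller lifts. For a normed group, $\gr$ is the associated graded group. We use Berkovich spaces and their \'etale cohomology \cite{Be}, including base change for $Rf_!$ and Poincar\'e duality. Points may take values in any complete algebraically closed extension of $\C$. When we study a single residue class, we replace $\C$ by such an extension with $|\C^\times|=\mathbb{R}_{>0}$. We always assume that $n$ is a prime different from $p$.
\end{notation}

\section{Preliminaries}

\subsection{The Lubin-Tate tower at infinite level}

We recall the following description from \cite[Section 23]{GH}, \cite[Section 2]{W2} and \cite[Section 2]{BW}. See also \cite[Section 6]{SW}.

Let $H$ be the formal $\OO_F$-module with logarithm $\sum_{j\ge0}T^{q^{nj}}/\pi^j$. Its universal cover $\tH$ is the perfectoid open unit disc, equipped with the structure of an $F$-vector space. A point $X$ has coordinates $X^{q^k}$ $(k\in\ZZ)$. A sum of points of $\tH$ always refers to the group law. Its coordinates are those of the ordinary sum, up to terms smaller than the larger summand. The algebra $D$ acts on $\tH$. Here $\FF_{q^n}$ acts by multiplication, and the uniformizer $\Pi$, with $\Pi^n=\pi$, acts by $X\mapsto X^q$. The group $\OO_D^\times$ preserves $|X|$. The quasi-logarithms
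$$l_i(X)=\sum_{j\in\ZZ}\pi^{-j}X^{q^{i+nj}}$$
are $F$-linear. For $z=(z_0,\dots,z_{n-1})\in\C^n$, we define $z_k$ for all $k\in\ZZ$ by $z_{k+n}=z_k/\pi$, and put
$$l_z(X)=\sum_{i=0}^{n-1}z_il_i(X)=\sum_{k\in\ZZ}z_kX^{q^k},\qquad V_z=\ker l_z .$$
The group $D^\times$ acts on these vectors by $l_{zd}=l_z\circ d$.

For $z\ne0$, the space $V_z$ has dimension $n$ over $F$. The space $\MM_\infty=\varprojlim\MM_K$ classifies the pairs of a point $z\in\PP^{n-1}$ and a basis $\alpha=(X_1,\dots,X_n)$ of $V_z$. The basis determines $z$, and the $X_j^{q^k}$ are analytic functions on $\MM_\infty$. The map $\MM_K=\MM_\infty/K\to\PP^{n-1}$ is the period map, which is \'etale.

Let $\tH_1$ be the universal cover of the top exterior power of $H$. It is the case $n=1$ of the above, with $\pm\pi$ in place of $\pi$. There is an alternating $F$-multilinear map $\delta:\tH^n\to\tH_1$ such that, for a suitable normalization of the logarithm of $\tH_1$,
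\begin{equation}\label{det}
\log\delta(X_1,\dots,X_n)=\det\bigl(l_i(X_j)\bigr)_{0\le i<n,\ 1\le j\le n}.
\end{equation}
On $\MM_\infty$, the map $\delta$ takes values in $\ker(\log)\setminus\{0\}\simeq F^\times$. In particular it is constant on connected subsets.

\subsection{Newton polygons}

Let $N_z:\ZZ\to\mathbb{R}$ be the largest function with $N_z(k)\le v(z_k)$ which is convex as a function of $q^k$. We have $N_z(k+n)=N_z(k)-1$, and the set of breaks of $N_z$ is non-empty and $n$-periodic. A {\it segment} is an interval $[k,k']$ between consecutive breaks. We put
$$\|X\|_z=\max_k|z_kX^{q^k}|=\max_k|\pi|^{N_z(k)}|X|^{q^k}.$$
This is a norm on the $F$-vector space $\tH$. We have $|l_z(X)|=\|X\|_z$ unless the maximum is attained at both ends of a segment. In that case we say that $X$ belongs to the segment. The norms of such $X$ form a discrete subset of $\mathbb{R}_{>0}$. Since $\|X\|_z$ is the supremum of $|l_z|$ on the disc of radius $|X|$, we have $N_{zd}=N_z$ for $d\in\OO_D^\times$.

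\begin{lemma}\label{newton}
1. The non-zero graded pieces of $V_z$ correspond to the segments. The leading term of $X^{q^k}$ identifies the piece of $[k,k']$ with the set of roots in $\gr\C$ of
$$P_{[k,k']}(x)=\sum_{j=k}^{k'}\bar z_j\,x^{q^{j-k}},$$
where $\bar z_j$ is the class of $z_j$ modulo $N_z(j)+$.\\
2. Let $f$ be a map from a connected space to $\tH$ which vanishes at some point, and let $s>0$. If $|l_z(f)|\le s$ (resp.\ $<s$) everywhere, then $\|f\|_z\le s$ (resp.\ $<s$) everywhere. Here $z$ may vary, provided that $N_z$ does not.
\end{lemma}

\begin{proof}
Every non-zero element of $V_z$ belongs to a segment. The piece of $[k,k']$ injects into the set of roots, which has dimension $k'-k$ over $\FF_q$. Over one period, both kinds of dimensions add up to $n$. This proves 1.

The function $\|f\|_z$ is locally constant wherever it exceeds $|l_z(f)|$. So a level set on which the conclusion of 2 fails is open and closed, and hence empty.
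\end{proof}

Let $B\subset\PP^{n-1}$ be a connected analytic subspace, and suppose that some fixed $k$ is a break of $N_z$ for all $z\in B$. The elements of $V_z$ belonging to the segments to the left of $k$ form, together with $0$, a locally constant lattice. Therefore the inverse image of $B$ in $\MM_K$ is a disjoint union of finite \'etale coverings. We call a connected component $\widetilde B$ of the inverse image of $B$ in $\MM_\infty$ a {\it sheet}. It is a torsor over $B$ under its stabilizer, the {\it monodromy group}, which is a compact subgroup of $\SL_n(F)$. The group $\GL_n(F)$ permutes the sheets transitively. All subspaces considered below are of this kind.

\section{Several subspaces of the period space}

\subsection{The spaces $\bY_\sigma$}\label{toric}

Let $\Delta$ be the set of functions $N$ on $\ZZ$ which are convex in $q^k$ and satisfy $N(k+n)=N(k)-1$, taken modulo constants. The jumps of the slope at $k=0,\dots,n-1$ are non-negative and are subject to one affine relation with positive coefficients. So $\Delta$ is a simplex of dimension $n-1$, whose faces correspond to the sets of breaks. Its barycenter is $N(k)=-k/n$. For $N\in\Delta$, we put $\bY_N=\{z\in\PP^{n-1}\mid N_z=N\}$.

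Let $\sigma$ be a closed simplex of the barycentric subdivision of $\Delta$. The polygons in $\sigma$ have a common break. Let $S$ be the set of breaks of the polygons in the interior of $\sigma$. We put
$$\bY_\sigma=\{z\mid N_z\in\sigma,\ v(z_k)=N_z(k)\ \text{for }k\in S\}.$$
This is the affinoid defined by requiring $(v(z_k))_k$ to lie in a rational polyhedron, which is the product of $\sigma$ and an orthant. The $\bY_\sigma$ cover $\PP^{n-1}$, and their polyhedra meet in common faces. Hence the formal spectra of their rings of power-bounded functions glue to a toric model $\mathfrak{P}_0$ of $\PP^{n-1}$.

The element $\Pi$ permutes the $\bY_\sigma$. For $d\in\OO_D^\times$, we have $v((zd)_k)\ge N_z(k)$, and equality holds on a formal open subset of each $\bY_\sigma$. It follows that $D^\times$ acts on $\mathfrak{P}_0$.

\begin{definition}
An {\it annulus of rank $r$} is a space of the form
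$$\{(u,w)\in\mathbb{G}_m^r\times\mathbb{A}^{n-1-r}\mid v(u)\in\Sigma,\ v(w_j)>\phi_j(v(u))\},$$
where $\Sigma\subset\mathbb{R}^r$ is the interior of a convex polytope and the $\phi_j$ are affine. Its {\it slices} are the open polydiscs obtained by fixing the leading terms of $u_1,\dots,u_r$. A {\it Kummer covering} is a connected covering obtained by adjoining roots, of order prime to $p$, of monomials in $u$.
\end{definition}

Such a space is fibred in open polydiscs over a polyannulus, so its $\FF_\ell$-cohomology is that of $\mathbb{G}_m^r$. A Kummer covering is again an annulus of rank $r$.

A formal fibre of $\mathfrak{P}_0$ over the interior of $\sigma$ is given by two data. The first is the set of $k$ with $v(z_k)=N_z(k)$. The second consists of the leading terms of those monomials of degree $0$ in these $z_k$ whose valuation is constant on $\sigma$. These monomials form a saturated sublattice. Taking for $u$ a basis of a complement, we see that the formal fibre is an annulus of rank $\dim\sigma$. Its slices are residue classes of spaces $\bY_N$.

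\subsection{CM points}\label{cm}

The {\it unramified base points} are the $n$ coordinate points of $\PP^{n-1}$. The {\it ramified base points} are the points
$$z_k=\varpi^{-k}\eta^{q^k},\qquad\text{where } \eta^{q^n-1}\in\FF_q^\times,\quad\varpi^n=\eta^{q^n-1}\pi .$$
These finitely many points are permuted by $\Pi$ and $\FF_{q^n}^\times$. Their $D^\times$-orbits form a compact set. It consists of the eigenlines of the subfields of degree $n$ of $D$, that is, of the CM points.

Every unramified base point is a translate of $(1,0,\dots,0)$. The substitution $X\mapsto\eta X$ identifies $H$ with the formal module attached to the uniformizer $\eta^{q^n-1}\pi$, and only rescales the $z_k$. Thus, when we study a ramified base point, we may assume that $\eta=1$.

\subsection{The spaces $\bZ_c$}\label{tubes}

We define closed polydiscs $\bZ_c$ $(c>0)$ around each base point $z^0$.

Suppose first that $z^0=(1,0,\dots,0)$. Put $\theta=1/(q^n-1)$ and $\lambda(h)=\min_j(q^{nj}h-j)$. The function $\lambda$ is concave and strictly increasing. We have $\lambda(h)=h$ on $[\theta,q^n\theta]$ and $\lambda(q^nh)=\lambda(h)+1$. Moreover $v(l_i(Y))\ge\lambda(q^iv(Y))$, and $l_i(Y)$ has a single leading monomial unless $q^iv(Y)\in q^{n\ZZ}\theta$.

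Let $h_1,\dots,h_n$ be the functions of $c\ge0$ which are affine between consecutive integers and satisfy
$$h_j(2f)=q^{nf}\theta,\quad h_j(2f+1)=q^{nf+j}\theta\quad(j<n),\qquad h_n(f)=q^{nf}\theta$$
for integers $f\ge0$. We put $\rho_j=\lambda(h_j)$, with indices read modulo $n$, and $\beta_i=\rho_i-q^i\theta$ for $1\le i<n$. We define
$$\bZ_c=\{(1,z_1,\dots,z_{n-1})\mid v(z_i)\ge\beta_i(c)\}.$$
These radii are chosen so that the following lemma holds.

\begin{lemma}\label{weights}
Let $c>0$, $1\le i<n$ and $1\le j\le n$.\\
1. We have $\beta_i+\lambda(q^ih_j)\ge\rho_{i+j}$. Equality holds exactly when $i+j=n$, or when $i+j<n$ and $c\le1$.\\
2. We have $\rho_{i+j}-\rho_j<\rho_n-\rho_{n-i}$ if $j\ne n-i$. The number $\rho_n-\rho_i$ is an integer only if $c$ is an even integer.\\
3. We have $\beta_1\ge\dots\ge\beta_{n-1}$ and $1+\beta_{n-1}>\max(\beta_1,0)$.
\end{lemma}

\begin{proof}
At $c=0,1,2$, the values of $\rho_j$ are $\theta,\ q^j\theta,\ \theta+1$, except that $\rho_n(2)=\theta+2$. So the difference of the two sides in 1 takes the following values at $c=0,1,2$:
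$$(0,0,1)\ \text{if } i+j<n,\qquad(0,0,0)\ \text{if } i+j=n,$$
$$(0,1,1)\ \text{if } i+j>n,\ j<n,\qquad(0,1,2)\ \text{if } j=n.$$
The difference is concave on $[0,1]$ and on $[1,2]$. If it vanishes at both ends of one of these intervals, then $q^ih_j$ crosses no corner of $\lambda$, and the difference vanishes on the interval. Replacing $c$ by $c+2$ adds its value at $c=2$. This proves 1.

The functions in 2 and 3 are affine between consecutive integers. Replacing $c$ by $c+2$ adds $1$ to $\rho_i$ and $2$ to $\rho_n$. So 2 and 3 follow from the values above.
\end{proof}

Suppose next that $z^0=(\varpi^{-k})_k$ with $\varpi^n=\pi$. We write $z_k=\varpi^{-k}(1+\eps_k)$, where $k\in\ZZ/n$ and $\sum\eps_k=0$. We put $\beta_i(c)=c/2n$ and define
$$\bZ_c=\{z\mid v(\eps_i)\ge\beta_i(c)\}.$$

In both cases we put $\bZ_c^\circ=\bigcup_{c'>c}\bZ_{c'}$ for $c\ge0$. The space $\bZ_0^\circ$ is the residue class of $z^0$ in $\bY_{N_{z^0}}$.

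\begin{lemma}\label{nested}
Two $D^\times$-translates of $\bZ_c$ are equal or disjoint.
\end{lemma}

\begin{proof}
In the ramified case, $D^\times$ acts through ${\rm PGL}_n(\OO_\C)$ in the coordinates $\varpi^kz_k$, and $\bZ_c$ is a ball for the standard metric.

In the unramified case, it suffices to consider $d=\sum b_j\Pi^j\in\OO_D^\times$. The $k$-th coordinate of $(z-z^0)d$ is an integral combination of the $z_i$ with $1\le i\le k$ and of the $\pi z_i$ with $i>k$. By Lemma \ref{weights}.3, it follows that $\bZ_cd$ is the parallel translate of $\bZ_c$ by $(b_i/b_0)_i$.
\end{proof}

\section{Analysis of the tower over a polydisc}

For $Y=(Y_1,\dots,Y_n)\in\tH^n$ and $\eps\in\C^n$, we consider the row vector
$$L_\eps(Y)=(l_\eps(Y_1),\dots,l_\eps(Y_n))\in W:=\C^n .$$
The algebra $M_n(F)$ acts on the right on $\tH^n$ and on $W$, and $L_\eps$ commutes with these actions.

Fix a point $(z,\alpha)$ of $\MM_\infty$ with $z\in\C^n$, and a linear hyperplane $T\subset\C^n$ not containing $z$. Fix norms on $T$ and $W$ which have orthonormal bases. Let
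$$U=\{z+\eps\mid\eps\in T,\ |\eps|<1\},$$
and let $\widetilde U$ be the sheet through $\alpha$. Let $\Lambda\subset\tH^n$ be a subgroup which is a perfectoid open polydisc. We assume the following.
\begin{enumerate}
\item[(A1)] $\widetilde U\subset\alpha+\Lambda$.
\item[(A2)] For $Y\in\Lambda$ and $0\ne\eps\in T$, we have $|L_z(Y)|<1$ and $|L_\eps(Y)|<|L_\eps(\alpha)|=|\eps|$.
\end{enumerate}
Let $W_\alpha\subset W$ be the hyperplane $\{L_\eps(\alpha)\mid\eps\in T\}$. For $a\in M_n(F)$, let $|a|$ be its operator norm on $W$.

\begin{definition}
We say that $U$ is {\it special} if there is a non-zero $a\in M_n(F)$ of trace zero whose leading term preserves $\gr W_\alpha\subset\gr W$.
\end{definition}

\begin{proposition}\label{crit}
Assume that $U$ is not special.\\
1. The monodromy group of $\widetilde U$ is $Q=\{g\in\SL_n(F)\mid\alpha g\in\alpha+\Lambda\}$. It is an open pro-$p$ subgroup of $\SL_n(F)$. It depends only on $z+T$, on the two norms and on $\delta(\alpha)$.\\
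2. If $\LL$ is a finite smooth $\FF_\ell[Q]$-module with $\LL^Q=0$, regarded as a sheaf on $U$, then $H_c^*(U,\LL)=0$.\\
3. There is $e\in T$ such that, in every connected finite covering of $U$ dominated by $\widetilde U$, the inverse image of each line parallel to $e$ is an increasing union of closed discs.
\end{proposition}

\begin{proof}
{\it Step 1: a linear form.} Choose an orthonormal basis $\eps_1,\dots,\eps_{n-1}$ of $T$. For $\alpha'\in\alpha+\Lambda$, define a linear form on $W$ by
$$x_{\alpha'}(u)=\frac{\det(u,L_{\eps_1}(\alpha'),\dots,L_{\eps_{n-1}}(\alpha'))}{\det(z,\eps_1,\dots,\eps_{n-1})}.$$
The form $x=x_\alpha$ has kernel $W_\alpha$. By (A2), its norm does not depend on $\alpha$, and
\begin{equation}\label{xclose}
|x_{\alpha'}-x|<|x|.
\end{equation}
Write $x\circ a$ for $u\mapsto x(ua)$. Since $U$ is not special, the restriction of $x\circ a$ to $W_\alpha$ has norm $|a||x|$ whenever $\tr a=0$. Since $|\tr a|\le|a|$ and $p\nmid n$, the decomposition $M_n(F)=F\oplus\mathfrak{sl}_n(F)$ is orthogonal. It follows that $|x\circ a|=|a||x|$ for all $a\in M_n(F)$. For $g\in Q$ we have $x_{\alpha g}=x\circ g^{-1}$, so \eqref{xclose} gives
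\begin{equation}\label{gsmall}
|g-1|<1\qquad(g\in Q).
\end{equation}

Up to $F^\times$, the elements of $\mathfrak{sl}_n(F)$ have only finitely many leading terms. As the residue field of $\C$ is infinite, we can choose $e\in T$ with $|e|=1$ and
\begin{equation}\label{generic}
|x(L_e(\alpha)a)|=|a||x|\qquad\text{for all }a\in\mathfrak{sl}_n(F).
\end{equation}

{\it Step 2: the derivative of $\delta$.} Put $t=\delta(\alpha)$. Let $\alpha'=(X_1',\dots,X_n')$ be any point of $\widetilde U$, lying over $z'\in U$. For $a\in M_n(F)$, define $\chi_a:\tH^n\to\tH_1$ by
$$\chi_a(Y)=\sum_j\delta(X_1',\dots,X'_{j-1},(Ya)_j,X'_{j+1},\dots,X_n').$$
Then
\begin{equation}\label{chi}
\chi_a(\alpha'\gamma)=\tr(\gamma a)\,t\quad(\gamma\in M_n(F)),\qquad\log\chi_a(Y)=x_{\alpha'}(L_{z'}(Y)a).
\end{equation}
The first formula holds because $\delta$ is alternating. For the second, differentiate \eqref{det} after multiplying the matrix on the left by the matrix with rows $z',\eps_1,\dots,\eps_{n-1}$. The first row of the product vanishes at $\alpha'$, so only its derivative contributes.

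Let $\|\cdot\|$ be the norm on $\tH_1$ attached to $\log$, and define a norm on $M_n(F)$ by
$$\nu(\gamma)=\max_{a\ne0}\frac{|\tr(\gamma a)|\,\|t\|}{|a||x|}.$$
Its values are discrete, and $F\oplus\mathfrak{sl}_n(F)$ is orthogonal for it. Both $\nu(b\gamma)$ and $\nu(\gamma b)$ are at most $|b|\nu(\gamma)$. For $0<s<1$, we put
$$G_s=\{g\in\GL_n(F)\mid|g-1|<1,\ \nu(g-1)\le s\},\qquad Q_s=G_s\cap\SL_n(F).$$
These are groups, normalized by all $g$ with $|g-1|<1$.

Take $\alpha'=\alpha$ for a moment. By (A2) and \eqref{chi}, we have $|\log\chi_a|<|a||x|$ on $\Lambda$ for $a\ne0$. Lemma \ref{newton}.2 gives $\|\chi_a\|<|a||x|$ on $\Lambda$. We evaluate at $\alpha(g-1)$ and use \eqref{gsmall}. This shows that
\begin{equation}\label{upper}
Q\subset Q_s\quad\text{for $s$ close to $1$.}
\end{equation}

{\it Step 3: monodromy of discs.} Let $\alpha'$ be arbitrary again. Let $\mathbb{D}_s=\{z'+we\mid|w|\le s\}$, let $\widetilde{\mathbb{D}}_s$ be its sheet through $\alpha'$, and let $P_s$ be its monodromy group. By (A1), we have $P_s\subset Q$. We show that $P_s=Q_s$.

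For $\alpha''\in\widetilde{\mathbb{D}}_s$ over $z'+we$, put $f_a(\alpha'')=\chi_a(\alpha''-\alpha')$. We have $L_{z'}(\alpha''-\alpha')=-wL_e(\alpha'')$. By \eqref{chi}, \eqref{xclose} and (A2), we get, for $a\ne0$,
\begin{equation}\label{linear}
\log f_a=-w\bigl(x(L_e(\alpha)a)+\text{a term of absolute value}<|a||x|\bigr).
\end{equation}
Lemma \ref{newton}.2 gives $\|f_a\|\le s|a||x|$. Since $f_a(\alpha'g)=\tr((g-1)a)t$, we obtain $P_s\subset Q_s$.

Now let $\tr a=0$ and $s|a||x|=\|t\|$. The disc $\|Y\|\le\|t\|$ in $\tH_1$ has a coordinate $y$ with the following two properties. Its value at $bt$ reduces to $\bar b$ for $b\in\OO_F$. Up to smaller terms, $\log Y=\kappa(y^q-y)$ with $|\kappa|=\|t\|$. By \eqref{linear} and \eqref{generic}, the function $y(f_a)$ satisfies
\begin{equation}\label{AS}
y^q-y=w/w_0
\end{equation}
modulo $0+$, for some constant $w_0$ with $|w_0|=s$. By Hensel's lemma, $\widetilde{\mathbb{D}}_s$ maps to the covering of $\mathbb{D}_s$ defined by \eqref{AS}. This covering is Galois with group $\FF_q$, and it is itself a closed disc. Therefore
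\begin{equation}\label{char}
P_s\longrightarrow\FF_q,\qquad g\longmapsto\tr((g-1)a)\bmod\pi
\end{equation}
is a surjective homomorphism.

Let $\mathfrak{g}_s$ be the graded piece of degree $s$ of $(\mathfrak{sl}_n(F),\nu)$. Its non-zero $\FF_q$-linear forms are the maps $\gamma\mapsto\tr(\gamma a)\bmod\pi$ with $a$ as above. Hence the map $P_s\to\mathfrak{g}_s$, which takes $g$ to the trace-zero part of $g-1$, is a surjective homomorphism.

Given $g\in G_s$, choose $g_1\in P_s$ with the same image in $\mathfrak{g}_s$. The trace-zero part of $g_2=g_1^{-1}g$ satisfies $\nu<s$. After division by the scalar $\tr(g_2)/n\in1+\pi\OO_F$, the element $g_2$ therefore lies in $G_{s'}$ for some $s'<s$. We repeat this argument. As the values of $\nu$ are discrete and $P_s$ is compact, we get $G_s\subset P_s\cdot(1+\pi\OO_F)$. Since $p\nmid n$, taking determinants gives $P_s=Q_s$. The same argument shows that $Q_s/Q_{<s}\simeq\mathfrak{g}_s$, where $Q_{<s}=\bigcup_{s'<s}Q_{s'}$. Together with (A1) and \eqref{upper}, this proves 1.

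{\it Step 4: cohomology.} The $Q_s$ are normal pro-$p$ subgroups of $Q$. So $\LL$ is a direct sum of modules, on each of which some $Q_{<s}$ acts trivially while $Q_s$ has no invariants. We may assume that $\LL$ is one of them.

After a finite extension of $\FF_\ell$, the restriction of $\LL$ to any of the discs $\mathbb{D}_s$ is a sum of non-trivial characters of $\mathfrak{g}_s$. Each of them factors through a map \eqref{char}. Since the covering \eqref{AS} is a disc, we get $H^*(\mathbb{D}_s,\LL)=0$. This holds for every centre $z'$, with the same radius $s$.

Consider the two maps ${\rm pr},m:U\times\{|w|\le s\}\to U$ given by $(z',w)\mapsto z'$ and $(z',w)\mapsto z'+we$. Both are trivial fibrations in closed discs. By base change, we have $Rm_!m^*\LL=\LL$ and $R{\rm pr}_!m^*\LL=0$. This proves 2.

The same argument applies to a disc $\mathbb{D}_s$ in place of $U$. It shows that every connected finite covering of $\mathbb{D}_s$ dominated by $\widetilde{\mathbb{D}}_s$ has $H^1=0$. A smooth connected affinoid curve with $H^1=0$ is a closed disc. Since $P_s=Q$ for $s$ close to $1$, this proves 3.
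\end{proof}

\section{Reduction of the tower over $\bY_N$ and $\bZ_c$}

\subsection{Calculation of the reduction over $\bY_N$}\label{calcY}

Let $z\in\bY_N$, and let $U$ be its residue class. Choose a break $k_0$ and an orthogonal basis $\alpha=(X_j)$ of $V_z$. We put
$$T=\{\eps_{k_0}=0\},\qquad|\eps|=\max_k\frac{|\eps_k|}{|\pi|^{N_z(k)}},\qquad|u|=\max_j\frac{|u_j|}{\|X_j\|_z}\quad(u\in W),$$
$$\Lambda=\{Y\mid\|Y_j\|_z<\|X_j\|_z\text{ for all }j\}.$$
We have $|l_\eps(X)|\le|\eps|\|X\|_z$. If $\alpha'\in\widetilde U$ lies over $z'=z+\eps$, then $|l_{z'}(X_j'-X_j)|=|l_\eps(X_j)|<\|X_j\|_z$. So (A1) follows from Lemma \ref{newton}.2.

In (A2), only the equality needs a proof. Suppose that $|\eps|=1$ and $|L_\eps(\alpha)|<1$. For each segment $[k,k']$, the polynomial $\sum_{j=k}^{k'}\bar\eps_jx^{q^{j-k}}$ vanishes at all roots of $P_{[k,k']}$. Hence it is a scalar multiple of $P_{[k,k']}$. As $\bar z_k\ne0$ at each break, the scalar does not depend on the segment. It is zero because $\eps_{k_0}=0$. This contradicts $|\eps|=1$.

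Now let $N$ be a vertex of the subdivision, and let $n_1,\dots,n_m$ be the lengths of the segments in one period. We normalize all leading terms by powers of $\pi$. The leading terms of $\alpha$ give a basis $x^{(i)}$ of the roots of each polynomial $P_{[k,k']}$. This basis determines the polynomial up to a scalar, and $\bar z_k/\bar z_{k'}=\pm\mu(x^{(i)})^{q-1}$. The only relation among the $x^{(i)}$ comes from the periodicity of $\bar z$, and reads $\prod_i\mu(x^{(i)})^{q-1}=\pm1$. We have shown the following.

\begin{proposition}\label{redY}
Every residue class of $\bY_N$ satisfies (A1) and (A2). If $N$ is a vertex of the subdivision, the leading terms of $\alpha$ define a finite \'etale covering of the reduction of $\bY_N$, which is a union of varieties of type 1.
\end{proposition}

\subsection{Analysis of the special residue classes in $\bY_N$}

We keep the notation of subsection \ref{calcY}. We regard $\gr W$ as the space of $\gr F$-linear maps $\gr V_z\to\gr\C$. The hyperplane $\overline W=\gr W_\alpha$ consists of the maps $X\mapsto\sum\bar\eps_jX^{q^j}$, where $j$ runs over the segment of $X$. Let $\mathfrak{a}$ be the graded algebra of the endomorphisms of $\gr V_z$ which preserve $\overline W$. Assume that $U$ is special. Then $\mathfrak{a}\ne\gr F$.

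The action on $\gr W/\overline W$ defines a homomorphism $\mathfrak{a}\to\gr\C$. We claim that it is injective. Otherwise $\overline W$ contains a non-zero homogeneous form $f:\gr V_z\to\gr F$. This form vanishes on all pieces except those of one segment $[k,k']$ and of its translates by $n\ZZ$. We subtract a multiple of $\bar z$ from the corresponding $\bar\eps$. As in subsection \ref{calcY}, we may then assume that $\bar\eps_k=\bar\eps_{k'}=0$. The non-zero function $\sum_{k<j<k'}\bar\eps_jX^{q^j}$ has at most $q^{k'-k-2}$ zeros. But $f$ has $q^{k'-k-1}$ zeros on the piece of $[k,k']$. This proves the claim.

Hence $\mathfrak{a}$ is a graded field, over which $\gr V_z$ is free. As $n$ is prime, $\mathfrak{a}$ has degree $n$ over $\gr F$, and there are two cases.

Suppose that $\mathfrak{a}=\FF_{q^n}[\pi^{\pm1}]$. Then there is one segment in each period. After applying a power of $\Pi$, we may take it to be $[0,n]$. On the corresponding piece, $\overline W$ is spanned by the functions $X^q,\dots,X^{q^{n-1}}$. The action of $\FF_{q^n}\subset\mathfrak{a}$ commutes with taking $q$-th roots of functions, and $X,\dots,X^{q^{n-1}}$ are linearly independent. So, if the span of $X^q,\dots,X^{q^m}$ is stable, the span of $X,\dots,X^{q^{m-1}}$ is stable, and so is the intersection of the two. By descending induction, the line spanned by $X$ is stable. Thus the roots of $P_{[0,n]}$ form an $\FF_{q^n}$-line in $\gr\C$. This means that $\bar z_1=\dots=\bar z_{n-1}=0$.

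Suppose that $\mathfrak{a}=\FF_q[a^{\pm1}]$ with $a^n\in\FF_q^\times\pi$. Then every integer is a break. Choose generators $X_k$ of the pieces of $[k,k+1]$ with $aX_k=X_{k-1}$, and put
$$\zeta_k=\bar z_kX_k^{q^k}=-\bar z_{k+1}X_k^{q^{k+1}}.$$
The hyperplane $\overline W$ is defined by $\sum_{k\in\ZZ/n}f(X_k)/\zeta_k=0$. Since it is stable under $a$, the ratio $\varpi=\zeta_{k-1}/\zeta_k$ does not depend on $k$, and $\varpi^n\in\FF_q^\times\pi$. We have $\zeta_k^{q-1}=-\bar z_k^q/\bar z_{k+1}$. Hence the $n$-periodic sequence $r_k=\varpi\bar z_{k+1}/\bar z_k$ satisfies $r_k=r_{k-1}^q$. Writing $r_0=\eta^{q-1}$, we find that $\bar z_k$ is proportional to $\varpi^{-k}\eta^{q^k}$, with $\varpi^n=\eta^{q^n-1}\pi$. This proves the following.

\begin{proposition}\label{spY}
A special residue class of $\bY_N$ contains a base point.
\end{proposition}

\subsection{Calculation of the reduction over $\bZ_c$: the unramified case}\label{calcU}

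Let $E=F(\FF_{q^n})\subset D$, with Frobenius automorphism $\varphi$. We have $l_i(bY)=\varphi^i(b)l_i(Y)$ for $b\in E$. Choose $\xi\in\ker l_0$ with $v(\xi)=\theta$. We identify $F^n$ with $E$. Every $\alpha\in\tH^n={\rm Hom}_F(E,\tH)$ can be written uniquely as
$$\alpha(b)=b\xi+\sum_{j=1}^n\varphi^j(b)Y_j .$$
The point $\alpha^0$ with all $Y_j=0$ lies over $z^0$. Let $\Lambda_c$ be the group defined by $v(Y_j)\ge h_j(c)$ for all $j$, and let $\Lambda_c^\circ$ be defined by the strict inequalities. We write elements of $W={\rm Hom}_F(E,\C)$ as $u=\sum_{k=1}^nu_k\varphi^k$. We take $T=\{\eps_0=0\}$, and the norms
$$|u|=\max_k|u_k|/|\pi|^{\rho_k},\qquad|\eps|=\max_i|\eps_i|/|\pi|^{\beta_i}.$$

Let $\alpha\in\alpha^0+\Lambda_c$ lie over $z\in\bZ_c$. For $\eps\in T$ we have
\begin{equation}\label{Leps}
L_\eps(\alpha)_k=\eps_kl_k(\xi)+\sum_{i+j\equiv k}\eps_il_i(Y_j),
\end{equation}
where the first term is absent for $k=n$. By Lemma \ref{weights}.1, no term has norm greater than $|\eps|$. For $k<n$, only the first term and the terms with $i+j=k$ can have norm $|\eps|$. So the leading part of $\eps\mapsto(L_\eps(\alpha)_k)_{k<n}$ is triangular and invertible. Since $\lambda$ is strictly increasing, (A2) holds with $\Lambda=\Lambda_c^\circ$.

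In the same way, the equation $L_z(\alpha)=0$ gives
\begin{align}
l_0(Y_k)+z_kl_k(\xi)+\sum_{i+j=k}z_il_i(Y_j)&\equiv0\pmod{\rho_k+}\qquad(k<n),\label{U1}\\
l_0(Y_n)+\sum_{i=1}^{n-1}z_il_i(Y_{n-i})&\equiv0\pmod{\rho_n+}.\label{U2}
\end{align}
The sum in \eqref{U1} can be omitted if $c>1$. If $c\notin\ZZ$, each $l_0(Y_k)$ is congruent to a single monomial. Then the residue class of $z$ determines $Y_1,\dots,Y_n$ successively modulo $\Lambda_c^\circ$.

For $|x|\le1$, up to smaller terms, we have $l_0(x\xi)=\xi(x-x^{q^n})$ and $l_i(x\xi)=(x\xi)^{q^i}$ for $0<i<n$. If $c=2f$, we substitute
$$Y_j=\pi^f(x_j\xi)\ \ (j<n),\qquad Y_n=\pi^{2f}(y\xi),\qquad z_i=\pi^f\xi^{1-q^i}e_i .$$
Then \eqref{U1} and \eqref{U2} reduce to
\begin{equation}\label{Ueven}
e_k=x_k^{q^n}-x_k,\qquad y^{q^n}-y=\sum_ie_ix_{n-i}^{q^i}.
\end{equation}
If $c=2f+1$, we substitute
$$Y_j=\pi^f\Pi^j(x_j\xi)\ \ (j<n),\qquad Y_n=\pi^{2f+1}(y\xi),\qquad z_i=\pi^fe_i,$$
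and we obtain
\begin{equation}\label{Uodd}
e_k=-x_k^{q^k}-\sum_{i+j=k}e_ix_j^{q^k},\qquad y^{q^n}-y=\sum_ie_i(x_{n-i}-x_{n-i}^{q^n}).
\end{equation}
Here the first sum is present only if $f=0$. For $f>0$, the exchange of $x_i$ and $x_{n-i}$ turns the equation for $y$ into that of \eqref{Ueven}. We summarize the result.

\begin{proposition}\label{redU}
For $c\notin\ZZ$, the reduced equations have one solution over each residue class of $\bZ_c$. For $c\in\ZZ$, they define a finite \'etale covering of the perfection of the reduction of $\bZ_c$. It is the perfection of the variety of type 2 if $c=1$, and of type 3 if $c\ge2$.
\end{proposition}

\subsection{Analysis of the special residue classes: the unramified case}

The hyperplane $W_\alpha$ has an equation $u_n=\sum_{k<n}\omega_ku_k$ with $v(\omega_k)\ge\rho_n-\rho_k$. Write $a\in{\rm End}_F(E)$ as $\sum_{i=0}^{n-1}a_i\varphi^i$ with $a_i\in E$. Then $ua=\sum u_k\varphi^k(a_i)\varphi^{k+i}$ and $\tr a={\rm Tr}_{E/F}(a_0)$. By Lemma \ref{weights}.2, modulo operators of norm less than $|a|$, we have
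$$(ua)_k=\varphi^k(a_0)u_k\quad(k<n),\qquad(ua)_n=a_0u_n+\sum_{k<n}\varphi^k(a_{n-k})u_k .$$
Suppose that $a\ne0$ has trace zero and that its leading term preserves $\gr W_\alpha$. Then
$$\bigl|(a_0-\varphi^k(a_0))\omega_k+\varphi^k(a_{n-k})\bigr|<|a|\,|\pi|^{\rho_n-\rho_k}\qquad(k<n).$$
If $|a_0|<|a|$, these inequalities make all entries of $a$ smaller than $|a|$, which is absurd. So $|a_0|=|a|$. The leading coefficient of $a_0$ has trace zero, so it does not lie in $\FF_q$. As $n$ is prime, $|a_0-\varphi^k(a_0)|=|a|$ for $0<k<n$. Therefore each $\omega_k$ is congruent to an element of $E$ modulo $(\rho_n-\rho_k)+$.

If $c$ is not an even integer, Lemma \ref{weights}.2 shows that $\omega_k\equiv0$ for all $k$. By \eqref{Leps}, this means that $v(l_i(Y_{n-i}))>\lambda(q^ih_{n-i})$ for all $i$. For $c\notin\ZZ$, it follows that $v(Y_j)>h_j$ for $j<n$, and so $z\in\bZ_c^\circ$. For $c=2f+1$, it follows that all $\bar x_j$ lie in $\FF_{q^n}$, and by \eqref{Uodd} so do all $\bar e_i$. The residue class of $z$ then contains the CM point $z^0(1+\pi^f\sum\bar e_i\Pi^i)$.

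If $c=2f$, then \eqref{Leps} gives $\omega_k\equiv\pi^fx_{n-k}^{q^k}$. So all $\bar x_j$ lie in $\FF_{q^n}$, and \eqref{Ueven} gives $z\in\bZ_c^\circ$. We have proved the following.

\begin{proposition}\label{spU}
In the unramified case, a special residue class of $\bZ_c$ contains a CM point.
\end{proposition}

\subsection{Calculation of the reduction over $\bZ_c$: the ramified case}\label{calcR}

All indices now lie in $\ZZ/n$. Put $m_r=\varpi^{-r}l_r$ and $m=\sum_rm_r=l_{z^0}$. We have $m_r(\Pi X)=\varpi m_{r+1}(X)$. Choose $\xi\in\ker m$ belonging to the segment $[0,1]$, and put $\|X\|=\|X\|_{z^0}/|\xi|$. Then $|m_r(X)|\le|\xi|\|X\|$. The leading terms are as follows.
\begin{itemize}
\item If $|\varpi|^{f+1}<\|X\|<|\varpi|^f$, then $m_{-f}(X)$ has a single leading monomial, and the other $m_r(X)$ are smaller.
\item If $X=\Pi^f(x\xi)$ with $|x|\le1$, then, modulo terms smaller than $|\varpi^f\xi|$, we have $m_{-f}(X)=\varpi^f\xi x$ and $m_{1-f}(X)=-\varpi^f\xi x^q$, and the other $m_r(X)$ vanish.
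\end{itemize}

We write $\alpha=(X_0,\dots,X_{n-1})$ in the form
$$X_j=\Pi^{-j}(\xi+Y_*+Y_j),\qquad\sum_jY_j=0 .$$
The point $\alpha^0$ with $Y_*=Y_j=0$ lies over $z^0$. Put $s=|\varpi|^{c/2}$. Let $\Lambda_c$ be defined by $\|Y_j\|\le s$ and $\|Y_*\|\le s^2$, and let $\Lambda_c^\circ$ be defined by the strict inequalities.

We multiply the $j$-th coordinate of $W$ by $\varpi^j/\xi$. For $z_k=\varpi^{-k}(1+\eps_k)$ we then have
$$L_z(\alpha)_j=\xi^{-1}\sum_r(1+\eps_{j+r})\,m_r(\xi+Y_*+Y_j).$$
We decompose $u\in W$ into its mean $u_*$ and a vector $u'$ with sum zero. We identify $T$ with the space of the $\eps$ with sum zero. With $|\cdot|_\infty$ the maximum norm, we put
$$|u|=\max(|u'|_\infty/s,\ |u_*|/s^2),\qquad|\eps|=|\eps|_\infty/s .$$

Let $\alpha\in\alpha^0+\Lambda_c$ lie over $z\in\bZ_c$. For $\eps\in T$, we have
\begin{equation}\label{LR}
L_\eps(\alpha)'_j=\eps_j-\eps_{j+1}+(\text{terms smaller than }|\eps|_\infty),\qquad L_\eps(\alpha)_*=\sum_i\omega_i\eps_i,
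\end{equation}
where
$$\omega_i=(n\xi)^{-1}\sum_jm_{i-j}(Y_j),\qquad|\omega_i|\le s,\qquad\sum_i\omega_i=0 .$$
The map $\eps\mapsto(\eps_j-\eps_{j+1})_j$ is an isometry of the vectors with sum zero, because $p\nmid n$. So (A2) holds with $\Lambda=\Lambda_c^\circ$. The equation $L_z(\alpha)=0$ gives
\begin{equation}\label{R}
|\xi^{-1}m(Y_j)+\eps_j-\eps_{j+1}|<s,\qquad\xi^{-1}m(Y_*)+\sum_i\omega_i\eps_i=0 .
\end{equation}
If $c\notin\ZZ$, neither $s$ nor $s^2$ lies in $|\varpi|^\ZZ$. Then \eqref{R} determines $\alpha$ modulo $\Lambda_c^\circ$ from the residue class of $z$.

If $2f<c<2f+2$, then \eqref{R} shows that
\begin{equation}\label{omega1}
|n\omega_i-(\eps_{i+f+1}-\eps_{i+f})|<s .
\end{equation}
For $c=2f+1$, we substitute $\eps=\varpi^{c/2}e$ and $nY_*=\Pi^c(y\xi)$. The second equation in \eqref{R} then reduces to the equation of type 4.

For $c=2f$, we make the same substitutions, and we also put $Y_j=\Pi^f(x_j\xi)$. Modulo $0+$, we get
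\begin{equation}\label{omega2}
x_j^q-x_j\equiv e_j-e_{j+1},\qquad n\varpi^{-f}\omega_i\equiv x_{i+f}-x_{i+f-1}^q,\qquad\sum_jx_j\equiv0 .
\end{equation}
So \eqref{R} reduces to the equations of type 5. This gives the following.

\begin{proposition}\label{redR}
For $c\notin\ZZ$, the reduced equations have one solution over each residue class of $\bZ_c$. For $c\in\ZZ$, they define a finite \'etale covering of the reduction of $\bZ_c$. It is of type 4 if $c=2f+1$, and of type 5 if $c=2f$.
\end{proposition}

\subsection{Analysis of the special residue classes: the ramified case}

In our coordinates, an element $a\in M_n(F)$ acts by
$$(ua)_j=\sum_{r=0}^{n-1}(b_r+a_{r,j})\varpi^ru_{j-r},\qquad b_r,\,a_{r,j}\in F,\qquad\sum_ja_{r,j}=0,$$
and $\tr a=nb_0$. Let $\mathsf{S}$ be the shift $(\mathsf{S}u)_j=u_{j-1}$. The operator $\sum b_r\varpi^r\mathsf{S}^r$ preserves the decomposition $u=(u',u_*)$. Its non-zero terms have distinct norms, so it has a single leading term $b\mathsf{S}^r$ with $b\in F(\varpi)$.

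Consider the remaining part of $a$. Its block $u'\mapsto(ua)_*$ is a linear form $\psi$ with coefficients in $F(\varpi)$. Since $\sum_ja_{r,j}=0$, we have $|\psi|_\infty=\max|a_{r,j}\varpi^r|$. For our norm on $W$, this block has norm $|\psi|_\infty/s$, while the other blocks have norm at most $|\psi|_\infty$. Thus, modulo operators of norm less than $|a|$, we have
$$(ua)'=b\mathsf{S}^ru',\qquad(ua)_*=bu_*+\psi(u').$$

Write the equation of $W_\alpha$ as $u_*=\omega'(u')$. Suppose that $a\ne0$ has trace zero and that its leading term preserves $\gr W_\alpha$. Then
$$|b\,\omega'\circ(1-\mathsf{S}^r)+\psi|_\infty<|a|\,s .$$
As in the unramified case, this forces $|b|=|a|$. We have $r\ne0$, because $b_0=0$. Since $n$ is a prime different from $p$, the operator $1-\mathsf{S}^r$ is invertible over $\OO_F$ on the vectors with sum zero. So $\omega'$ has coefficients in $F(\varpi)$, modulo terms smaller than $s$. By \eqref{LR}, the same holds for the $\omega_i$.

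If $c$ is not an even integer, then $s\notin|\varpi|^\ZZ$, and therefore $|\omega_i|<s$. By \eqref{omega1}, we get $z\in\bZ_c^\circ$.

If $c=2f$, then \eqref{omega2} shows that $\bar x_j-\bar x_{j-1}^q\in\FF_q$ for all $j$. Applying $x\mapsto x^q-x$, we get $\bar e_j-\bar e_{j+1}=(\bar e_{j-1}-\bar e_j)^q$. So $\bar e_{j+1}-\bar e_j^q$ does not depend on $j$. It is zero because $\sum\bar e_j=0$. Hence $\bar e_j=\bar e_f^{\,q^{j-f}}$ with $\bar e_f\in\FF_{q^n}$, and the residue class of $z$ contains the CM point $z^0(1+\bar e_f\Pi^f)$. We have proved the following.

\begin{proposition}\label{spR}
In the ramified case, a special residue class of $\bZ_c$ contains a CM point.
\end{proposition}

\subsection{The sheets over $\bZ_c$}

So far we have assumed that $\alpha\in\alpha^0+\Lambda_c$. We now justify this, in both cases at once.

\begin{lemma}\label{sheet}
1. The sheet over $\bZ_c$ through $\alpha^0$ lies in $\alpha^0+\Lambda_c$. At each of its points, (A1) holds for the residue class with $\Lambda=\Lambda_c^\circ$.\\
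2. Let $k\ge0$ be an integer, and let $k<c<k+1$. If a point of the sheet over $\bZ_k^\circ$ through $\alpha^0$ lies over $\bZ_c$, then it lies in $\alpha^0+\Lambda_c$.
\end{lemma}

\begin{proof}
Let $c(\alpha)$ be the supremum of the $c>0$ with $\alpha\in\alpha^0+\Lambda_c$, and put $c(\alpha)=0$ if there is none. Define $c(z)$ in the same way, using the $\bZ_c$. Both functions are continuous, with values in $[0,\infty]$.

Let $\alpha$ lie over $z$, and suppose that $c'=c(\alpha)<c(z)$. Then $c'$ is an integer. Indeed, $z$ and $z^0$ lie in the same residue class of $\bZ_{c'}$. If $c'\notin\ZZ$, Proposition \ref{redU} or \ref{redR} would give $\alpha\in\alpha^0+\Lambda_{c'}^\circ$, which contradicts the definition of $c'$.

Consequently $\min(c(\alpha),c)$ takes finitely many values over $\bZ_c$, and so it is constant on a sheet. Over a residue class, the reduced equations have finitely many solutions. So a sheet over the residue class is covered by finitely many disjoint open cosets of $\Lambda_c^\circ$, and it lies in one of them. This proves 1.

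Over $\bZ_k^\circ$, the open condition $c(\alpha)>k$ is equivalent to the closed condition $c(\alpha)\ge\min(c(z),k+1)$. This proves 2.
\end{proof}

\section{Analysis of the spaces $\MM_K$}

\subsection{Construction of the models}

We start with the model $\mathfrak{P}_0$ of subsection \ref{toric}. Its formal fibres which contain CM points are the spaces $\bZ_0^\circ$ attached to the base points.

Suppose that a closed point of a model has formal fibre $\bZ_k^\circ$, for an integer $k\ge0$. Let $w_i$ $(1\le i<n)$ be the coordinate $z_i$ or $\eps_i$ of subsection \ref{tubes}, divided by $\pi^{\beta_i(k)}$. For a sufficiently divisible $M$, we blow up the ideal
$$\Bigl(\pi^M,\ w_i^{M/(\beta_i(k+1)-\beta_i(k))}\ \ (1\le i<n)\Bigr)$$
at this point, and we normalize. This toric modification divides $\bZ_k^\circ$ into formal fibres of two kinds:
\begin{itemize}
\item the residue classes of $\bZ_{k+1}$;
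\item annuli of rank $1$ in $\bZ_k^\circ\setminus\bZ_{k+1}$, whose slices are residue classes, other than $\bZ_c^\circ$, of the spaces $\bZ_c$ with $k<c<k+1$.
\end{itemize}
Finitely many residue classes of $\bZ_{k+1}$ contain CM points. By Lemma \ref{nested}, they are translates of $\bZ_{k+1}^\circ$. We repeat the construction at each of them.

In the limit we obtain a model $\mathfrak{P}$ of the complement of the CM points in $\PP^{n-1}$. The valuation of the above ideal at $z$ depends only on $c(z)$. So Lemma \ref{nested} shows that $D^\times$ acts on $\mathfrak{P}$. The special fibre has one stratum for each simplex $\sigma$, and one for each vertex and each edge of the trees formed by the translates of the $\bZ_k$. The formal fibres along a stratum of codimension $r$ are annuli of rank $r$.

No slice of these annuli is special. For the residue classes of $\bY_N$, and for those of $\bZ_c$ with $c\in\ZZ$, this follows from Propositions \ref{spY}, \ref{spU} and \ref{spR}. For $c\notin\ZZ$, the proofs of the last two show that only $\bZ_c^\circ$ can be special.

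Let $\mathfrak{M}_K^\circ$ be the normalization of $\mathfrak{P}$ in $\MM_K$. The inverse image of a small affine formal open subset of $\mathfrak{P}$ is a disjoint union of affinoids, and we glue the formal spectra of their rings of power-bounded functions. By the finiteness theorem of Grauert-Remmert \cite[6.4]{BGR}, the result is a model with reduced special fibre, and the transition maps are finite. The action of $\GL_n(F)\times D^\times$ extends to this tower. The formal fibres of an affinoid are connected \cite{Bo}. So the formal fibres of $\mathfrak{M}_K^\circ$ are the connected components of the inverse images of those of $\mathfrak{P}$. We define the strata in the same way.

To construct $\mathfrak{M}_K$, we normalize $\mathfrak{P}_0$ in $\MM_K$ and pull back the above blow-ups one point at a time. We stop at a point as soon as its formal fibre maps isomorphically to a translate of $\bZ_k^\circ$. Such a point is counted in the open stratum which surrounds it, and its formal fibre is an open polydisc. A finite \'etale covering splits near each CM point, and the set of CM points is compact. Hence the process stops over each quasi-compact part, and $\mathfrak{M}_K$ is a model of the whole of $\MM_K$. All its other formal fibres are formal fibres of $\mathfrak{M}_K^\circ$.

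It remains to prove (a) and (b) of Theorem \ref{main}, for both kinds of models.

\subsection{The formal fibres}

Let $\bA$ be a formal fibre of $\mathfrak{P}$, of rank $r$. Let $G$ be the monodromy group of a sheet $\widetilde\bA$.

\begin{lemma}\label{kummer}
There is a Kummer covering $\bA_1\to\bA$ whose monodromy group $G_1\subset G$ is the monodromy group of every sheet in $\widetilde\bA$ over a slice of $\bA$.
\end{lemma}

\begin{proof}
By Proposition \ref{crit}.1, the monodromy group $Q$ over a slice is a pro-$p$ group. So $Q\subset G_1$ for any Kummer covering. We need one with $G_1\subset Q$.

Suppose that $\bA$ is a formal fibre of $\mathfrak{P}_0$. Then $Q$ is the subgroup of $\SL(V_z)$ which acts trivially on $\gr V_z$. The breaks of $N_z$ are constant on $\bA$. By Lemma \ref{newton}.1, the piece of $[k,k']$ is identified, compatibly with monodromy, with the set of roots of $\sum_{j=k}^{k'}z_jx^{q^{j-k}}$. For each segment in one period, we adjoin a function $u$ with $u^{q^{k'-k}-1}=z_k/z_{k'}$. A connected component of the result is a Kummer covering $\bA_1$. After the substitution $x=uy$ and division by $z_ku$, the polynomial becomes
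$$y^{q^{k'-k}}+\sum_{k<j<k'}b_jy^{q^{j-k}}+y,\qquad|b_j|\le1 .$$
A power of $b_j$ is a monomial in $z$, and this monomial has constant reduction on $\bA$. Hence $b_j$ has constant reduction on $\bA_1$. The reduced polynomial is separable, so the polynomial splits over $\bA_1$. This gives $G_1\subset Q$.

If $\bA$ is a residue class of a translate of $\bZ_k$, there is nothing to prove. Suppose finally that $\bA\subset\bZ_k^\circ\setminus\bZ_{k+1}$. We may assume that $\widetilde\bA$ lies in the sheet over $\bZ_k^\circ$ through $\alpha^0$. Let $\alpha\in\widetilde\bA$ lie over $z$, let $g\in G$, and put $c=c(z)$. By Lemma \ref{sheet}.2, both $\alpha$ and $\alpha g$ lie in $\alpha^0+\Lambda_c$. Since $c\notin\ZZ$, Propositions \ref{redU} and \ref{redR} give $\alpha g\in\alpha+\Lambda_c^\circ$. Thus $G\subset Q$, and we can take $\bA_1=\bA$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(a)]
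Let $\LL$ be a finite smooth $\FF_\ell[G]$-module with $\LL^{G_1}=0$. Let $R\subset\bA\times\bA$ be the open subspace of the pairs of points which lie in the same slice. The projections $p_1,p_2:R\to\bA$ are smooth, and their geometric fibres are the slices. As these are open polydiscs, we have $Rp_{2!}p_2^*\LL\simeq\LL[2-2n]$. By Lemma \ref{kummer} and Proposition \ref{crit}.2, we have $Rp_{1!}p_2^*\LL=0$. Hence
\begin{equation}\label{van}
H_c^*(\bA,\LL)=0 .
\end{equation}

A formal fibre of $\mathfrak{M}_K^\circ$ over $\bA$ is isomorphic to $\widetilde\bA/G'$ for an open subgroup $G'\subset G$. Since $G_1$ is a normal pro-$p$ subgroup of $G$, we have
$$\FF_\ell[G/G']=\FF_\ell[G/G'G_1]\oplus\LL,\qquad\LL^{G_1}=0 .$$
By \eqref{van} and Poincar\'e duality, $\widetilde\bA/G'$ has the same cohomology as $\widetilde\bA/G'G_1$. The latter is a Kummer covering of $\bA$, and hence an annulus of rank $r$. This proves the first assertion.

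Let $r=0$. We project $\bA$ to an open polydisc of dimension $n-2$ along the vector $e$ of Proposition \ref{crit}.3. Each geometric fibre in $\widetilde\bA/G'$ is an increasing union of closed discs. It is also a formal fibre of a smooth affinoid curve, and hence a wide open curve. A wide open curve of genus $0$ with one end is an open disc.
\end{proof}

\subsection{The irreducible components}

\begin{proof}[Proof of Theorem \ref{main}(b)]
Up to translation, an open stratum lies over the reduction of an affinoid $B$, where $B=\bY_N$ for a vertex $N$ of the subdivision, or $B=\bZ_c$ for an integer $c\ge1$. Let $\widetilde B$ be the sheet through an orthogonal basis in the first case, and through $\alpha^0$ in the second. Let $G$ be its monodromy group.

Propositions \ref{redY}, \ref{redU} and \ref{redR} describe a finite \'etale covering of the perfection of the reduction of $B$. It lifts uniquely to a finite \'etale covering of the smooth model of $B$. By Hensel's lemma, $\widetilde B$ maps onto a connected component $B'$ of the generic fibre of this lift. The reduction of $B'$ is smooth, and its perfection is $\mathcal{N}^{\rm perf}$ with $\mathcal{N}$ as in the theorem.

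Let $U$ be a residue class of $B$ which is not special. Two points $\alpha$ and $\alpha g$ over $U$ have the same image in $B'$ exactly when $\alpha g\in\alpha+\Lambda$. By Proposition \ref{crit}.1, this means that $g$ lies in the monodromy group $Q$ over $U$. The same proposition shows that $Q$ does not depend on $\alpha$. So $Q$ is normal in $G$, and $B'=\widetilde B/Q$. Moreover, each residue class of $B'$ over $U$ has connected inverse image in $\widetilde B$.

A connected component of the inverse image of $B$ in $\MM_K$ is isomorphic to $\widetilde B/G'$ for an open subgroup $G'\subset G$. The group $J=G'Q/Q$ acts freely on the reduction of $B'$. The map $\widetilde B/G'\to B'/J$ induces a finite map of reductions. By the previous paragraph, this map is bijective over a dense open subset. Its target is normal, and its source is equidimensional. Hence it is a universal homeomorphism, and induces an isomorphism of perfections. If $K\cap G\subset Q$, then $J=1$ for the image of $\widetilde B$. This completes the proof of Theorem \ref{main}.
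\end{proof}

\subsection{Combinatorial data}

Table 1 lists the components of $\mathfrak{P}$. For each of them it gives the type of the components above it, and the number of its points which are blown up. These numbers are read off from subsection \ref{cm} and from the proofs of Propositions \ref{spU} and \ref{spR}.

\begin{center}
\begin{tabular}{|l|c|c|}
\hline
affinoid in $\PP^{n-1}$ & type & points blown up\\
\hline
$\bY_N$, $N$ a vertex of $\Delta$ & 1 $(m=1)$ & $1$\\
$\bY_N$, $N$ the barycenter of another proper face & 1 $(1<m<n)$ & $0$\\
$\bY_N$, $N$ the barycenter of $\Delta$ & 1 $(m=n)$ & $n(q^n-1)/(q-1)$\\
unramified $\bZ_c$, $c$ odd & 2 $(c=1)$, 3 $(c>1)$ & $q^{n(n-1)}$\\
unramified $\bZ_c$, $c$ even & 3 & $1$\\
ramified $\bZ_c$, $c$ odd & 4 & $1$\\
ramified $\bZ_c$, $c$ even & 5 & $q^{n-1}$\\
\hline
\end{tabular}

\medskip
Table 1: The components of $\mathfrak{P}$
\end{center}

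For $n=2$, the curves of type 1 have degrees $q(q^2-1)$ and $q-1$ over the components in the first and third rows. So they carry $q(q^2-1)$ and $2(q^2-1)$ points which are blown up. These are the numbers of singular points found in \cite{Ts} on the corresponding components of the reduction of $\mathcal{X}(\pi^2)$.

\end{document}
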